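# The Yamabe problem for edge-cone metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Yamabe problem in every dimension $n\ge3$ for metrics with cone angles less than $2\pi$ along a submanifold of codimension two, under a topological condition on the meridians. For a connected edge, the condition is that the meridian is not null-homotopic in the complement. We show that the condition cannot be dropped in any dimension. We also prove the conjecture of Akutagawa and Mondello that an edge-cone sphere of angle greater than $2\pi$ has no Yamabe minimizer.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $n\ge3$. Let $\Sigma=\bigsqcup_j\Sigma_j$ be a nonempty closed submanifold of codimension two, and put $M^\circ=M\setminus\Sigma$. In tubular coordinates $(y,r,\theta)$ about $\Sigma_j$, the model metric of angle $2\pi\beta_j$ is
$$\bar g=g_\Sigma+dr^2+\beta_j^2r^2(d\theta+\alpha)^2,$$
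where $g_\Sigma$ is a smooth metric and $\alpha$ is a connection form on the normal bundle.

A smooth metric $g$ on $M^\circ$ is *conormal* if the components of $g-\bar g$ in the coframe $dy,dr,r\,d\theta$, and all their derivatives by $\partial_y,r\partial_r,\partial_\theta$, are $O(r^\gamma)$ for some $\gamma>0$. It is an *edge-cone metric* if these components are moreover polyhomogeneous. This means that they have termwise differentiable asymptotic expansions $\sum r^b(\log r)^mc_{b,m}(y,\theta)$, with real exponents $b>0$ and smooth coefficients. This is the usual notion of smoothness on stratified spaces [ACM2]. It covers orbifold metrics and Kähler–Einstein edge metrics [JMR].

Put $a=\frac{4(n-1)}{n-2}$, $2^*=\frac{2n}{n-2}$, and
$$E_g(u)=\int_{M^\circ}(a|du|^2+R_gu^2)\,dv_g,\qquad Y(M,g)=\inf_{0\ne u\in H^1}\frac{E_g(u)}{\|u\|_{2^*}^2}.$$
A minimizer gives a conformal metric of constant scalar curvature. Let $Y_n$ be the Yamabe constant of the round sphere, and set $Y_\beta=\beta^{2/n}Y_n$. Let $C_\beta$ be the flat two-dimensional cone of angle $2\pi\beta$. The *edge-cone sphere* $S^n_\beta$ is the unit sphere of $\mathbb R^{n-1}\times C_\beta$.

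### Previous results

For smooth metrics, Aubin [Au] and Schoen [S] proved that $Y<Y_n$ except on the conformal sphere. This solves the Yamabe problem.

Akutagawa, Carron and Mazzeo developed the existence and regularity theory on stratified spaces [ACM1, ACM2]. They showed that a minimizer exists if $Y$ is strictly below a local Yamabe constant, which Mondello [Mo] computed. For $\beta=\min\beta_j<1$ these results give:
$$Y(M,g)\le Y_\beta,\quad\text{and a minimizer exists if }Y(M,g)<Y_\beta.\tag{1}$$

The missing part is the analogue of the Aubin–Schoen theorem, which can fail for singular spaces.

- Viaclovsky [V] found four-dimensional orbifolds with an isolated singularity and no minimizer.
- Akutagawa and Mondello [AM] showed that $S^n_\beta$ has no minimizer for $\beta\ge2$. They conjectured the same for $1<\beta<2$.
- For isolated conical points, Freguglia and Malchiodi [FM] proved the strict inequality under genericity and stability assumptions. They asked for criteria covering other singularities. See also [FMM] for a min-max approach.
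- For global quotients by finite groups, the strict inequality is the equivariant problem studied by Hebey–Vaugon [HV] and Madani [Ma].

I know of no general result for edges of arbitrary angle.

### New results

A *meridian* of $\Sigma_j$ is an element of $\pi_1(M^\circ)$ freely homotopic to a small normal circle around $\Sigma_j$, with either orientation. Consider the following condition on a component $\Sigma_0$.

> **(T)** If a meridian of $\Sigma_0$ is a product of $l\ge0$ meridians of $\Sigma_{j_1},\dots,\Sigma_{j_l}$, then $\sum_i(1-\beta_{j_i})\ge1-\beta_0$.

This resembles Troyanov's condition for conical two-spheres [T]. When all angles are equal, it says only that the meridian of $\Sigma_0$ is nontrivial.

If (T) fails, some map $S^2\to M$ meets $\Sigma_0$ transversally exactly once. So (T) holds for all angles if $\pi_2(M)=0$, or if $\Sigma_0$ is null-homologous mod 2.

**Theorem A.** *Let $g$ be an edge-cone metric with all $\beta_j\in(0,1)$. Suppose that some component $\Sigma_0$ of smallest angle $2\pi\beta$ satisfies (T). Then $Y(M,g)<Y_\beta$ unless $(M,g)$ is conformal to $S^n_\beta$. In either case a Yamabe minimizer exists.*

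There is no spin, orientability, genericity or curvature assumption.

**Theorem B.** *For every $n\ge3$ and all sufficiently small $\beta>0$, there is an edge-cone metric on $S^2\times S^{n-2}$, of angle $2\pi\beta$ along $\{pt\}\times S^{n-2}$, with $Y=Y_\beta$ and no minimizer. It is a smooth orbifold metric when $1/\beta$ is an integer.*

Thus (T) cannot be omitted from Theorem A. We do not claim that every pair $(M,\Sigma)$ violating (T) carries such a metric.

**Theorem C.** *For every $n\ge3$ and $\beta>1$, the sphere $S^n_\beta$ has no Yamabe minimizer.*

### Method

Test functions must concentrate on the edge, where the curvature may be unbounded and conformal normal coordinates are unavailable. We first prove a stability inequality for $S^n_\beta$ (§3). It shows that, if $Y=Y_\beta$, the metric is conformally flat at an edge point to an order at which a mass is defined (§4). We then prove a positive mass theorem in which the edge extends to infinity (§5). This is where (T) is used.

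The use of the second variation modulo diffeomorphisms is inspired by Brendle [B] and by [FM]. We cite the minimal slicings of Schoen and Yau [SY]. Their singular regularity theory is needed only for $n\ge8$.

## 2. Preliminaries

Until §7, all angles are less than $2\pi$. We fix $\gamma\in(0,1)$ smaller than all the exponents $b$. Our Laplacian $\Delta$ is nonnegative, and $P_g=a\Delta+R_g$. We fix a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

**Scalar analysis.** A conormal metric is bi-Lipschitz to a smooth one, and $|R_g|\le Cr^{\gamma-2}$. We use three standard facts.

- The edge has zero capacity. So $C_c^\infty(M^\circ)$ is dense in $H^1$, and bounded solutions on $M^\circ$ are weak solutions on $M$.
- The form $\int r^{\gamma-2}u^2$ is compact on $H^1$, by the Sobolev inequality on the normal discs.
- The potential satisfies the Morrey bound $\int_{B_t}r^{\gamma-2}\le Ct^{n-2+\gamma}$. Hence weak solutions satisfy local sup estimates, the Harnack inequality and Hölder estimates [CFG, DF].

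**The flat cone.** Let $(\mathcal C,g_0)=\mathbb R^{n-2}\times C_\beta$, with position vector $x$, flat connection $\nabla$ and $\rho=|x|$. Put $w=r^{\gamma-2}\rho^{-\gamma}\ge\rho^{-2}$. Applying the second fact on dyadic annuli, and then Hardy's inequality, gives
$$\int_{\mathcal C}wu^2\le C\int_{\mathcal C}|du|^2\qquad(u\in C_c^\infty(\mathcal C^\circ)).\tag{2}$$

For a tensor $T$ defined near the vertex, write $T=\mathcal O(\varepsilon(\rho))$ if, for all multi-indices $I$ and all $j\ge1$,
$$|\partial_y^IT|\le C\varepsilon\rho^{-|I|},\qquad|\nabla^j\partial_y^IT|\le C\varepsilon\rho^{-|I|}r^{-j}(r/\rho)^\gamma .$$
We say that $T$ *has an expansion* if $T\sim\sum(\log\rho)^mT_{k,m}$ in the following sense. Each $T_{k,m}=\mathcal O(\rho^k)$ has flat components homogeneous of degree $k>0$. For every $N$, the tensor $T$ agrees with a finite partial sum up to $\mathcal O(\rho^N)$.

Near $p\in\Sigma_0$, an edge-cone metric has the form $g_0+h$, where $h$ has an expansion. To see this, apply Taylor's formula in $y$ and write $\log r=\log\rho+\log(r/\rho)$.

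Conversely, a metric $g_0+h$ with $h=\mathcal O(1)$ is conormal away from the vertex, in suitable coordinates. Indeed, $h$ has a limit on the edge which is smooth in $y$ and invariant under the holonomy, a rotation by $2\pi\beta$. This limit therefore has no mixed tangential-normal part. The square root of the normal block of the metric commutes with the holonomy, and gives the required linear change of normal coordinates.

**Expansion at the sphere.** Write $S=S^n_\beta$. Its metric is $g_S=\omega^2g_0$, where $\omega=2/(1+\rho^2)$. Let $V_0$ be its volume. Define
$$\mathcal J_g(u)=E_g(u)-(n-1)(n-2)\int|u|^{2^*}dv_g,\qquad\mathcal J_0=\mathcal J_{g_S}(1).$$
Since $Y_\beta=n(n-1)V_0^{2/n}$, for $V=\int|u|^{2^*}dv_g$ near $V_0$ we have
$$E_g(u)-Y_\beta\|u\|_{2^*}^2=\mathcal J_g(u)-\mathcal J_0+O\big((V-V_0)^2\big).\tag{3}$$

On $S^\circ$, let $L$ be the Lichnerowicz Laplacian, $\delta=-\operatorname{div}$, and $\delta^*X=\frac12\mathcal L_Xg_S$. The linearized scalar curvature and Einstein tensor are [Be]
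$$R'h=\Delta\operatorname{tr}h+\delta\delta h-(n-1)\operatorname{tr}h,$$
$$\mathcal Eh=\tfrac12Lh-(n-1)h-\delta^*\delta h-\tfrac12\nabla d\operatorname{tr}h-\tfrac12(R'h)g_S.$$
Both annihilate $\delta^*X$, and
$$\operatorname{tr}\mathcal Eh=(1-\tfrac n2)R'h,\qquad R'(fg_S)=(n-1)(\Delta-n)f.\tag{4}$$
Let $\mathcal H$ be the $H^1$ closure of the smooth symmetric 2-tensors with compact support in $S^\circ$. The form $B(h)=\int\langle\mathcal Eh,h\rangle$ extends continuously to $\mathcal H$.

Since $g_S$ is Einstein, for small $|h|$ we have pointwise
$$\big(R_{g_S+h}-(n-1)(n-2)\big)dv_{g_S+h}=\Big(2(n-1)+\operatorname{div}\Xi+Q+O\big(|h|^3+|h||\nabla h|^2\big)\Big)dv_S.\tag{5}$$
Here $\Xi=O(|\nabla h|)$ is a local expression, and $Q$ is quadratic in $(h,\nabla h)$ with $\int Q=-\frac12B(h)$.

**Lemma 1.** *Let $h$ satisfy $|h|\le\eta$, $|\nabla h|^2\le\eta^2w$ and $|\nabla^2h|\le\eta w$ on $\mathcal C^\circ$, with $\eta$ small. Put $h_S=\omega^2h$. For $\varphi\in H^1(S)$ and small $e=\|h_S\|_{H^1}+\|\varphi\|_{H^1}$,*
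$$\mathcal J_{g_S+h_S}(1+\varphi)=\mathcal J_0-\tfrac12B\big(h_S+\tfrac4{n-2}\varphi g_S\big)+O(\eta e^2)+o(e^2).$$

*Proof.* Logarithmic cutoffs show that $h_S\in\mathcal H$ and that no boundary terms arise at the edge. By (2), applied to $\omega^{(n-2)/2}\varphi$,
$$\int_S|\nabla h_S|^2\varphi^2\le C\eta^2e^2,\qquad\int_S|\nabla^2h_S|\varphi^2\le C\eta e^2.$$
Write $E(1+\varphi)=\int R+2\int R\varphi+E(\varphi)$. Use (5) in the first two terms, and integrate $\varphi\operatorname{div}\Xi$ by parts. The terms of order at most two give the stated expression, by conformal covariance. The other terms are bounded by integrals of
$$\eta\big(|h_S|^2+|\nabla h_S|^2+\varphi^2+|d\varphi|^2\big)+|\nabla h_S|^2(|\varphi|+\varphi^2)+|\nabla^2h_S|\varphi^2$$
and of $|\varphi|^{\min(3,2^*)}+|\varphi|^{2^*}$. The first integral is $O(\eta e^2)$, by the bounds above and Cauchy–Schwarz. The second is $o(e^2)$, by the Sobolev inequality. ∎

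## 3. Stability of the edge-cone sphere

Call a tensor *pure gauge* if it equals $\delta^*X+fg_S$ with $X,f$ smooth on $S^\circ$. Let $\mathcal G$ be the space of pure gauge tensors in $L^2$. Let $J$ generate the rotations of a coordinate plane in the factor $\mathbb R^{n-1}$.

**Proposition 2.** *There are $c>0$ and a bounded linear map $F:\mathcal H\to H^1(S)$ such that $h'=h-F(h)g_S$ satisfies*
$$\int\operatorname{tr}h'=0,\qquad B(h')\ge c\operatorname{dist}_{L^2}(\mathcal L_Jh,\mathcal G)^2.$$

The transverse traceless (TT) part of $h$ need not belong to $H^1$, so the usual Bochner argument does not apply. We use an explicit $L^2$ basis that allows the necessary singularities.

*Proof.* **Step 1: a basis.** Use the flat coordinates $y\in\mathbb R^{n-1}$ and $z=re^{i\beta\theta}$. Regard complex tensors on $S$ as ambient tensors annihilating the position vector. A monomial in $dy,dz,d\bar z$ has *spin* $s$ if it contains $s$ more factors $dz$ than $d\bar z$.

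For an integer $m>0$, let $\mathcal P_m$ consist of the tensors on $S$ whose components of spin $s$ have the form
$$z^\nu P(y),\qquad\nu=m/\beta-s,\quad P\text{ a polynomial}.$$
These tensors are single valued and lie in the Fourier mode $e^{im\theta}$. Put $\mathcal P_{-m}=\overline{\mathcal P_m}$. For $m=0$, use the components $z^\nu P(y)$ if $s\le0$ and $\bar z^\nu P(y)$ if $s>0$, with $\nu=|s|$.

Since $z\bar z=1-|y|^2$ on $S$, these forms are preserved by tangential projection, contraction and covariant differentiation. Because $\beta<1$, we have $\nu>-1$ for tensors of rank at most two. Such tensors are therefore in $L^2$. By Stone–Weierstrass they are dense in their Fourier mode.

For $m\ne0$, a tensor of rank $q$ in $\mathcal P_m$ is $O(r^{|m|/\beta-q})$, and for $m=0$ it is bounded. So integration by parts between ranks $0$ and $1$, or between ranks $1$ and $2$, produces no boundary term. The worst case for $m\neq0$ is $O(r^{2/\beta-2})$.

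The scalar Laplacian is also symmetric on $z^\nu\mathbb C[y]$. Indeed, the normal derivative of $P(y)$ is $O(r)$, so the boundary term is $O(r^{2\nu+2})$. Moreover,
$$\Delta(z^\nu y^I)=\ell(\ell+n-1)z^\nu y^I-z^\nu\textstyle\sum_i\partial_{y_i}^2y^I,\qquad\ell=\nu+|I|.\tag{6}$$

On tensors of rank $q$, the tangential part of the componentwise Laplacian is $\nabla^*\nabla+q$. It follows that $L$ and $\mathcal E$ are symmetric on $\mathcal P_m$ in ranks at most two. Locally $L$ is the Casimir operator of $\mathfrak{so}(n+1)$, so it preserves the finite-dimensional filtration by $\nu+\deg P$. Thus $L$ has an orthonormal eigenbasis in $\mathcal P_m$ on functions, on 1-forms and on symmetric 2-tensors.

**Step 2: decomposition.** Fix $m$ and an eigenvalue $\Lambda$, and call the three eigenspaces $V^0,V^1,V^2$. The first two lie in $H^1$. They are finite dimensional by integration by parts and Rellich's theorem.

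The operator $L$ commutes with $\operatorname{tr}$, $\delta$ and $\delta^*$. So the orthogonal complement of $\delta^*V^1+V^0g_S$ in $V^2$ consists of TT tensors. Every element of $V^2$ is therefore
$$T+\delta^*X+fg_S,\qquad T\in V^2\text{ TT},\quad X\in V^1,\quad f\in V^0.\tag{7}$$

On a TT tensor, the componentwise Laplacian is tangential and equals $\nabla^*\nabla+2=2\mathcal E$. By (6), if $T\neq0$ then $2\mathcal ET=\kappa T$, where $\kappa=\ell(\ell+n-1)$. Here $\ell=\nu+\deg P$ for every nonzero component of $T$. This number is the same for all components, because $\ell(\ell+n-1)$ is increasing for $\ell>-1$.

We claim that $\ell\ge\min(1,1/\beta-1)>0$. For $m>0$, a nonzero multiple of $dz^2$ does not annihilate the position vector. So $T$ has a nonzero component with $s\le1$, and there $\nu\ge1/\beta-1$. The case $m<0$ is conjugate. For $m=0$, $\ell$ is a nonnegative integer. If $\ell=0$, then $T$ is a constant ambient tensor annihilating all position vectors, so $T=0$. This proves the claim.

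The skew operator $\mathcal L_J$ preserves the TT and gauge parts of $V^2$. The components of $T$ have degree at most $\ell+1$ in $y$, so the eigenvalues of $\mathcal L_J$ on the TT part have modulus at most $\ell+3$. By the claim,
$$\|\mathcal L_JT\|_2^2\le(\ell+3)^2\|T\|_2^2\le C\kappa\|T\|_2^2.\tag{8}$$

**Step 3: conclusion.** Let $h$ be smooth with compact support in $S^\circ$. Decompose each eigencomponent of $h$ as in (7). By (4), the corresponding component of $R'h$ is $(n-1)(\Lambda-n)f$.

Let $F(h)$ be the solution of $(n-1)(\Delta-n)F=R'h$ orthogonal to $\ker(\Delta-n)$. Since $\|R'h\|_{H^{-1}}\le C\|h\|_{H^1}$, the map $F$ is bounded. We have $R'h'=0$. Integrating this gives $\int\operatorname{tr}h'=0$.

By (4), $h'$ is $B$-orthogonal to conformal variations. Parseval's identity for $\langle\mathcal Eh,h\rangle$ now gives
$$B(h')=B(h)-B(Fg_S)=\tfrac12\sum_{m,\Lambda}\kappa\,\|T_{m,\Lambda}\|_2^2.$$
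By (8), this is at least $c\operatorname{dist}(\mathcal L_Jh,\mathcal G)^2$. Both sides are continuous on $\mathcal H$. ∎

## 4. The local step

Fix $p\in\Sigma_0$ and write $g=g_0+h$ near $p$. After multiplying $g$ by $n/\operatorname{tr}_{g_0}g$ near $p$, the tensor $h$ is trace free and still has an expansion. If this expansion is nonzero, let $(\log\rho)^mH$ be its leading term. Thus $H$ has the least degree $k$, and $m$ is maximal for that degree.

Let $\mathcal W$ be the linearization at $g_0$ of the $(1,3)$ Weyl tensor if $n\ge4$, and of the Cotton tensor if $n=3$. On a simply connected flat manifold, $\mathcal W(H)=0$ if and only if $\mathcal L_Xg_0=H+fg_0$ for some $X,f$ [GG].

**Lemma 3.** *If $k\le\frac{n-2}2$ and $\mathcal W(H)\not\equiv0$, then $Y(M,g)<Y_\beta$.*

*Proof.* Put $\varepsilon(t)=t^k|\log t|^m$ and
$$A_\lambda=\begin{cases}\varepsilon(\lambda)^2&\text{if }2k<n-2,\\ \varepsilon(\lambda)^2|\log\lambda|&\text{if }2k=n-2.\end{cases}$$
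In both cases $\lambda^{n-2}=o(A_\lambda)$ as $\lambda\to0$.

Define $h_\lambda(x)=\chi(\lambda\rho/\rho_0)h(\lambda x)$ in flat components. It satisfies the hypotheses of Lemma 1, with $\eta\to0$ as $\rho_0\to0$. Below, $c$ and $C$ do not depend on $\rho_0$, and $\lambda$ is small depending on $\rho_0$. First,
$$\|\omega^2h_\lambda\|_{H^1}^2\le C\int_0^{2\rho_0/\lambda}\varepsilon(\lambda\rho)^2\rho^{n-3}(1+\rho)^{4-2n}d\rho\le CA_\lambda.\tag{9}$$

**A matching lower bound.** For a conformal field $K$, write $K\cdot H=\mathcal L_KH-\frac2n(\operatorname{div}K)H$. Then $\mathcal W(K\cdot H)=\mathcal L_K\mathcal W(H)$. Take $K=2y_1x-\rho^2\partial_{y_1}$.

We claim that $\mathcal W(K\cdot H)\not\equiv0$. The flow of $K$ is conjugate by inversion to a translation along the edge. It preserves $r^{-2}g_0$, and all its orbits tend to the vertex. The norm of $\mathcal W(H)$ in the metric $r^{-2}g_0$ is $O(\rho^k)$. If $\mathcal W(H)$ were invariant under the flow, it would therefore vanish. This proves the claim.

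Choose a ball $\Omega\Subset\mathcal C^\circ\cap\{1<\rho<2\}$ on which $\mathcal W(K\cdot H)\not\equiv0$. Then $K\cdot H$ has positive $L^2(\Omega)$ distance from the tensors $\mathcal L_Xg_0+fg_0$.

Up to a constant factor, $J=K+\partial_{y_1}$ is a rotation field as in §3, and $\mathcal L_J(\omega^2h_\lambda)=\omega^2J\cdot h_\lambda$. On $t\Omega$, as $t\to\infty$ and $\lambda t\to0$,
$$J\cdot h_\lambda=\lambda^k(\log\lambda t)^m\big(K\cdot H+o(t^{k+1})\big),\qquad dv_S\asymp t^{-2n}dv_{g_0}.$$
Summing over dyadic $t\in[t_0,\lambda^{-1/2}]$, for a fixed large $t_0$, gives
$$\operatorname{dist}\big(\mathcal L_J(\omega^2h_\lambda),\mathcal G\big)^2\ge c\sum_tt^{2-n}\varepsilon(\lambda t)^2\ge cA_\lambda.\tag{10}$$

**The test function.** Put $\varphi=-\frac{n-2}4F(\omega^2h_\lambda)$ and $u=1+\varphi$. Work in the metric $\omega^2(g_0+h_\lambda)$. The first variation of the volume vanishes by Proposition 2, so $V-V_0=O(A_\lambda)$. Now (3), Lemma 1, Proposition 2, (9) and (10) give
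$$E(u)-Y_\beta\|u\|_{2^*}^2\le\big(-c+C\eta+o(1)\big)A_\lambda.$$

Choose radial functions with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ for $\lambda\rho\le\rho_1$ and $\chi_1=0$ for $\lambda\rho\ge\rho_0$. For $\rho_1\ll\rho_0$ we can arrange $|d\chi_i|_{g_0}\le\eta/\rho$. Since $E(\chi_2u)\ge0$ for small $\eta$, inequality (2) gives
$$E(\chi_1u)\le E(u)+a\sum_i\int|d\chi_i|^2u^2\le E(u)+C\eta^2A_\lambda+O(\lambda^{n-2}).$$
The loss of volume is $O(\lambda^n+A_\lambda^{2^*/2})=o(A_\lambda)$. So for small $\rho_0$, and then small $\lambda$, the Yamabe quotient of $\chi_1u$ is less than $Y_\beta$. On the support of this function, the metric is conformal to a dilation of $g$. ∎

**Proposition 4.** *Suppose $Y(M,g)=Y_\beta$. After a conformal change and a change of coordinates near $p$, we have $g=g_0+\mathcal O(\rho^k)$ for some $k>\frac{n-2}2$.*

*Proof.* Suppose the leading degree satisfies $k\le\frac{n-2}2$. Then $\mathcal W(H)=0$ by Lemma 3. We show how to remove the leading term.

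On the universal cover of $\mathcal C^\circ$, solve $\mathcal L_Xg_0=H+fg_0$. The linearized Ricci tensor of the right side vanishes, so $\nabla^2f$ is a linear expression in $\nabla^2H$. Also $\nabla^2X$ is a linear expression in $\nabla H$ and $\nabla f$. Integrate along radial segments towards the edge. On any sector of finite angle in $\{\frac12\le\rho\le2\}$, this gives
$$|X|+|\nabla X|\le C,\qquad|\nabla^{j+1}X|\le Cr^{\gamma-j}\quad(j\ge1).\tag{11}$$
The same bounds hold for all $\partial_y^IX$.

The field $K_*=(\nabla_x-k-1)X$ is conformal Killing. By Liouville's theorem it is a sum of conformal Killing fields homogeneous of degrees $0,1,2$. Adding such fields to $X$, we arrange that $K_*=0$ if $k\ne1$, and that $K_*$ has degree two if $k=1$.

We next show that $X$ can be taken single valued. Let $\tau$ generate the deck group. The field $K'=\tau^*X-X$ is conformal Killing, and
$$(\nabla_x-k-1)K'=\tau^*K_*-K_*.$$
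If $k\ne1$, this forces $K'=0$. If $k=1$, comparing degrees shows that $K_*$ is single valued and that $K'=2\langle b,x\rangle x-\rho^2b$ for a constant vector $b$. The map $\tau^*-1$ is invertible on normal vectors, so after adding a field of degree two to $X$, we may assume $b$ is tangential. By (11), $\operatorname{div}K'=2n\langle b,y\rangle$ is $O(r^\gamma)$. Hence $b=0$.

Thus $X=X_0+(\log\rho)K_*$ on $\mathcal C^\circ$, with $X_0$ homogeneous of degree $k+1$. Set
$$Z=(\log\rho)^mX_0+\tfrac1{m+1}(\log\rho)^{m+1}K_*.$$
The trace-free part of $\mathcal L_Zg_0$ is $(\log\rho)^mH$, plus a term of degree $k$ with a lower power of $\log\rho$. The latter is absent if $m=0$.

Fix $0<k'<k$. By (11), $Z=\mathcal O(\rho^{1+k'})$ and $\nabla Z=\mathcal O(\rho^{k'})$. The holonomy fixes no nonzero normal vector. Integrating around a normal circle therefore bounds the normal component:
$$|\partial_y^IZ^\perp|\le Cr\rho^{k'-|I|}.$$
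It follows that $\Phi(x)=x-Z(x)$ is a bi-Lipschitz homeomorphism near $p$, preserving the edge and smooth off it. Cutting off $Z$ extends it to $M$.

The same bound shows that $\nabla^jT(Z,\dots,Z)=\mathcal O(\rho^{N+jk'})$ whenever $T=\mathcal O(\rho^N)$. By Taylor's formula, $\Phi^*g-g_0$ has an expansion. It equals $h-\mathcal L_Zg_0$ up to terms of degree at least $2k$.

Normalize the trace again. Either $m$ has decreased or $k$ has increased. All degrees stay in the additive semigroup generated by the original degrees, which is locally finite. So after finitely many steps the leading degree exceeds $\frac{n-2}2$. ∎

## 5. A positive mass theorem at the edge

In this section, $g$ is conormal, $Y(M,g)>0$, and $g=g_0$ near $p\in\Sigma_0$. Let $\Gamma=\chi(\rho/\rho_0)\rho^{2-n}$ in a chart about $p$. The function $P_g\Gamma$, computed on $M^\circ$, vanishes near $p$. Following the variational description in [HH], define the *mass* by
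$$\mathfrak m(g)=-\inf_{v\in H^1}I_g(v),\qquad I_g(v)=\int\Gamma P_g\Gamma+2\int vP_g\Gamma+E_g(v).\tag{12}$$

Let $v$ be the minimizer. Then $G=\Gamma+v$ solves $P_gG=0$ off $p$. Testing with its negative part shows $G\ge0$, and Harnack's inequality gives $G>0$. Green's formula gives
$$\mathfrak m(g)=-\int GP_g\Gamma=a(n-2)\,|S^{n-1}_\beta|\,v(p).$$

**Theorem 5.** *If $\Sigma_0$ satisfies (T), then $\mathfrak m(g)\ge0$.*

We use the following consequence of [SY].

**Slicing theorem.** *Let $X^n$ be a smooth closed oriented Riemannian manifold with $R>0$ and a map of nonzero degree to $S^2\times\mathbb T^{n-2}$. Then $X$ contains a smooth two-sphere $\mathcal S$, of nonzero degree over $S^2$, with $\int_{\mathcal S}R\,dA\le8\pi$.*

Indeed, Theorems 2.3 and 2.4 of [SY] give a minimal slicing whose last slice is a smooth closed oriented surface of nonzero degree over $S^2$, with positive weights $u_2,\dots,u_{n-1}$. Take a component $\mathcal S$ of nonzero degree. Let $\hat R$ be the scalar curvature of $g_{\mathcal S}+\sum u_i^2dt_i^2$. The formula for $\hat R$ in their Theorem 2.6, together with their Lemma 2.1, gives
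$$\hat R\ge R-\tfrac14\sum|d\log u_i|^2.$$
On the other hand,
$$\hat R=R_{\mathcal S}+2\sum\Delta\log u_i-\sum|d\log u_i|^2-\Big|\sum d\log u_i\Big|^2.$$
Integration gives $0<\int_{\mathcal S}R\le4\pi\chi(\mathcal S)$, as claimed.

*Proof of Theorem 5.* Suppose that $v(p)<0$.

**Step 1: compactification.** This step adapts an argument of Lohkamp [Lo]. Let $\psi>0$ equal $\rho^{2-n}$ near $p$, be radial on a flat ball about $p$, and equal $1$ outside that ball. By inversion, $\check g=\psi^{4/(n-2)}g$ has an end isometric to the complement of a ball in $\mathcal C$.

The function $U=G/\psi$ solves $P_{\check g}U=0$. Far out in the end it is less than $1$, and it tends to $1$. Choose a large coordinate sphere on which $U<1-2\epsilon$, for some $\epsilon>0$. Outside this sphere, compose $U$ with a smooth nondecreasing concave function that is the identity below $1-2\epsilon$ and constant above $1-\epsilon$. The result is a positive supersolution which is constant near infinity and is not a solution.

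Let $\Pi$ be the double of a large flat isosceles triangle with apex angle $\pi\beta$. It is a sphere with cone angles $2\pi\beta$, $\pi(1-\beta)$, $\pi(1-\beta)$. Take a large flat torus $\mathbb T^{n-2}$. Remove from $\Pi\times\mathbb T^{n-2}$ a large ball centred on the first edge, and glue in the truncation of $(M\setminus\{p\},\check g)$.

This gives a closed manifold $X$ with a conormal metric, again called $\check g$. Its edges are $\Sigma_0\#\mathbb T^{n-2}$, the other $\Sigma_j$, and two tori $T_1,T_2$. Call $d=2\pi-(\text{angle})$ the *deficit* of an edge. Each $T_i$ has deficit $\pi(1+\beta)$.

The supersolution extends by a constant to $X$. Pairing it with the first eigenfunction shows that $P_{\check g}$ has first eigenvalue $\lambda_1>0$. Collapsing the inserted piece gives a Lipschitz map $X\to\Pi\times\mathbb T^{n-2}$ of degree one.

If $X$ is not orientable, we apply the slicing theorem in its orientation cover, collapsing everything outside one copy of the outer piece. We then project the resulting sphere to $X$.

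**Step 2: smoothing.** We round off the edges, as in [LM], but keep track of the curvature this creates.

Embed the normal bundle of each edge isometrically in a trivial bundle with fibre $\mathbb R^N$. Let $\xi$ be a random vector with a smooth radial density supported in the open unit ball of $\mathbb R^N$. Its projection to any 2-plane has a fixed smooth radial density $q$.

For an edge of angle $2\pi b$ and small $\sigma>0$, define $A(r)$ by
$$\frac b{A(r)}=1-(1-b)\int_{|\zeta|<r/\sigma}q .$$
Use the metric $g_\Sigma+A^2dr^2+b^2r^2(d\theta+\alpha)^2$ on $r\le\sigma$, and interpolate from $\bar g$ to $\check g$ on $\sigma\le r\le2\sigma$. Since $A(0)=b$, this gives a smooth metric $\hat g_\sigma$ on $X$. It is uniformly bi-Lipschitz to $\check g$.

Let $\mathcal K\ge0$ be the Gauss curvature of the normal discs $r\le\sigma$, extended by zero. With $\zeta=re^{i\theta}$, we have
$$\mathcal K\,dA_{\rm disc}=-(b/A)'dr\,d\theta=d\cdot\sigma^{-2}q(\zeta/\sigma)\,d^2\zeta.\tag{13}$$
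By O'Neill's formula and the conormal bounds, $|R_{\hat g_\sigma}-2\mathcal K|\le Cr^{\gamma-2}$.

The metrics agree with $\check g$ outside shrinking tubes. Weak compactness in $H^1$ and compactness of the form $\int r^{\gamma-2}u^2$ therefore give
$$\liminf_{\sigma\to0}\lambda_1(P_{\hat g_\sigma}-2\mathcal K)\ge\lambda_1.$$
Change $\hat g_\sigma$ conformally by the first eigenfunction of this operator. For small $\sigma$, the new metric satisfies $R\,dA\ge(2\mathcal K+\lambda_1/2)\,dA_{\hat g_\sigma}$ on every surface.

The slicing theorem now gives a sphere $\mathcal S$ of nonzero degree over $\Pi$. Its $\hat g_\sigma$-area is bounded below, because the map to $\Pi$ is uniformly Lipschitz. So there is $c>0$, independent of $\sigma$, with
$$\int_{\mathcal S}\mathcal K\,dA_{\hat g_\sigma}\le4\pi-c.\tag{14}$$

**Step 3: counting intersections.** Move an edge to the graph of the normal section $\zeta=\sigma\xi_y$, where $\xi_y$ is the projection of $\xi$ to the normal plane at $y$. The intersections of $\mathcal S$ with this graph are the preimages of $\xi$ under the map
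$$(x,\xi^\perp)\longmapsto\sigma^{-1}\zeta(x)+\xi^\perp .$$
Here $x\in\mathcal S$ lies in the tube, and $\xi^\perp$ is orthogonal to the normal plane at $y(x)$.

For $|\xi^\perp|\le1$, the Jacobian of this map is the determinant of $\sigma^{-1}\nabla\zeta+O(1)$ on $T_x\mathcal S$. The map $\nabla\zeta$ is the orthogonal projection to the normal disc, so it does not increase area. By (13) and the area formula, the expected number of intersections is at most
$$(1+C\sigma)\,d^{-1}\int_{\mathcal S\cap\text{tube}}\mathcal K\,dA_{\hat g_\sigma}.$$
Almost every graph is transverse to $\mathcal S$.

Each graph is ambient isotopic to its edge. So for small $\sigma$, (14) yields a sphere transverse to the original edges whose intersection points have **total deficit less than $4\pi$**.

**Step 4: contradiction.** This sphere meets both $T_1$ and $T_2$, because its degree is nonzero. The two intersection counts have the same parity, because the tori are homologous. Each of these points has deficit greater than $\pi$, so there are at most three of them. Hence the sphere meets each $T_i$ exactly once. Its remaining intersections have total deficit less than
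$$4\pi-2\pi(1+\beta)=2\pi(1-\beta).$$

Let $\mu\in\pi_1(M^\circ)$ be the meridian in the gluing sphere. The regular part of that sphere is homotopy equivalent to a circle. Write
$$\pi_1(\Pi^\circ)=\langle\mu_0,\mu_1,\mu_2\mid\mu_0\mu_1\mu_2=1\rangle.$$
By van Kampen's theorem there is a homomorphism $\pi_1(X^\circ)\to\pi_1(M^\circ)$ which is induced by inclusion on the inserted piece, kills $\pi_1(\mathbb T^{n-2})$, and sends
$$\mu_0\mapsto\mu,\qquad\mu_1\mapsto\mu^{-1},\qquad\mu_2\mapsto1.$$

Our sphere shows that a product of meridians, one for each intersection point, is trivial in $\pi_1(X^\circ)$. Apply the homomorphism. Then $\mu$ is a product of meridians of $\Sigma$ with total deficit less than $2\pi(1-\beta)$. This contradicts (T). ∎

## 6. Proof of Theorem A

By (1), we may assume $Y(M,g)=Y_\beta$. We must show that $g$ is conformal to $S^n_\beta$. A minimizer then exists, since the constant function on $S^n_\beta$ has quotient $Y_\beta$.

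Fix $p\in\Sigma_0$. By Proposition 4, we may assume $g=g_0+h$ near $p$, with $h=\mathcal O(\rho^k)$ and $\frac{n-2}2<k<n$.

**Step 1: the mass exists and is nonnegative.** Let $g_\sigma$ be obtained by replacing $h$ with $(1-\chi(\rho/\sigma))h$. Keep $\Gamma$ fixed. Then $|P_{g_\sigma}\Gamma|\le C\rho^{k+2-n}w$, and $\rho^{2k+4-2n}w$ is integrable near $p$. By (2), the linear and quadratic parts of $I_{g_\sigma}$ converge in operator norm on $H^1$ as $\sigma\to0$. In particular $Y(M,g_\sigma)>0$ for small $\sigma$.

To treat the constant term, take $v\in C_c^\infty(M^\circ)$ and put
$$u_\lambda=(2\lambda)^{\frac{n-2}2}\Big(\chi(\rho/\rho_0)(\lambda^2+\rho^2)^{-\frac{n-2}2}+v\Big).$$
Let $\sigma$ be so small that $u_\lambda^{4/(n-2)}g_0$ is exactly the spherical metric on $\{\rho<3\sigma\}$. Compare with the full sphere, and integrate by parts on $\{\rho>\sigma\}$. The two boundary terms at $\rho=\sigma$ cancel. So for fixed $\sigma$,
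$$\mathcal J_{g_\sigma}(u_\lambda)=\mathcal J_0+(2\lambda)^{n-2}I_{g_\sigma}(v)+o(\lambda^{n-2}).\tag{15}$$

The metrics $g$ and $g_\sigma$ agree outside $\{\rho<2\sigma\}$. Apply (5) to both on this ball. The divergence terms cancel and there is no linear term. Hence
$$|\mathcal J_g(u_\lambda)-\mathcal J_{g_\sigma}(u_\lambda)|\le C\lambda^{n-2}\int_{\rho<2\sigma}\rho^{2k+4-2n}w\le C\lambda^{n-2}\sigma^{2k+2-n}.\tag{16}$$

By (15) and (16), $I_{g_\sigma}(0)$ is Cauchy as $\sigma\to0$. So $I_{g_\sigma}$ converges to a coercive quadratic functional $I_g$. By Theorem 5,
$$\mathfrak m(g):=-\inf I_g=\lim_{\sigma\to0}\mathfrak m(g_\sigma)\ge0.$$
This step used only $Y>0$ and the decay of $h$. So $\mathfrak m(g+t\dot g)\ge0$ as well, for small $t$ and any smooth symmetric tensor $\dot g$ with compact support in $M^\circ$.

**Step 2: the mass is zero.** The volume of $u_\lambda^{4/(n-2)}g$ is $V_0+O(\lambda^k)$. By (3), (15) and (16),
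$$0\le E_g(u_\lambda)-Y_\beta\|u_\lambda\|_{2^*}^2=(2\lambda)^{n-2}I_g(v)+o(\lambda^{n-2}).$$
By density, $I_g\ge0$ on $H^1$. Thus $\mathfrak m(g)=0$.

**Step 3: Ricci flatness.** Let $v$ minimize $I_g$, and put $G_p=\Gamma+v$. The local sup estimate on annuli gives
$$|v|\le C\big(\rho^{-(n-2)/2}+\rho^{k+2-n}\big)=o(\rho^{2-n}).$$
As in §5, $G_p$ is a positive continuous solution of $P_gG_p=0$ on $M\setminus\{p\}$. It tends to $+\infty$ at $p$.

The function $t\mapsto\mathfrak m(g+t\dot g)$ has a minimum at $t=0$. The first variation of $\inf I$ can be computed with $v$ fixed. By conformal covariance, it is the first variation of the total scalar curvature of the scalar-flat metric $g_p=G_p^{4/(n-2)}g$. Hence
$$\int\big\langle\operatorname{Ric}_{g_p},G_p^{4/(n-2)}\dot g\big\rangle\,dv_{g_p}=0$$
for every $\dot g$. So $g_p$ is Ricci flat on $M^\circ$. This conclusion transfers back to the original metric and coordinates.

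**Step 4: rigidity.** Apply this to two distinct points $p,q\in\Sigma_0$. Then $g_q=f^{-2}g_p$, where $f=(G_p/G_q)^{2/(n-2)}$. Both metrics are Ricci flat. The conformal change formula gives, with respect to $g_p$,
$$\nabla^2f=2c\,g_p,\qquad|df|^2=4cf$$
for some function $c$. Taking the divergence of the first equation shows that $c$ is constant on the connected manifold $M^\circ$. It is positive because $f$ is not constant. Rescale $G_q$ so that $c=1$.

The same formula shows that
$$g_*=\frac{4g_p}{(1+f)^2}=\frac{4g}{\big(G_p^{-2/(n-2)}+G_q^{-2/(n-2)}\big)^2}=:u^{4/(n-2)}g$$
has $\operatorname{Ric}=(n-1)g_*$. The function $2\arctan\sqrt f$ has unit gradient for $g_*$, and tends to $0$ at $q$ and to $\pi$ at $p$. Hence $\operatorname{dist}_{g_*}(p,q)\ge\pi$.

The function $u$ is positive and continuous on $M$ and solves the Yamabe equation, so it is Hölder continuous. The $y$-derivatives of the coefficients obey the same bounds as the coefficients. Difference quotients therefore give $\partial_y^Iu\in H^1_{\rm loc}$ for all $I$. Interpolating with the Hölder bound shows that $u|_\Sigma$ is smooth. After rescaling $r$ by $(u|_\Sigma)^{2/(n-2)}$, the metric $g_*$ is an iterated edge metric in the sense of [BKMR].

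By [BKMR, Theorem A], a compact $n$-dimensional stratified space with $\operatorname{Ric}\ge n-1$ on its regular part and cone angles at most $2\pi$ is an $\mathrm{RCD}(n-1,n)$ space. Such a space has diameter at most $\pi$. By Ketterer's maximal diameter theorem [K], $(M,g_*)$ is a spherical suspension with poles $p$ and $q$. The tangent cone at $q$ is $\mathcal C$, so the cross-section is $S^{n-1}_\beta$. Thus $(M,g_*)$ is isometric to $S^n_\beta$. ∎

## 7. Proof of Theorem B

We keep a neighbourhood of the edge of $S^n_\beta$ and fill its meridians with small discs. The construction is reminiscent of Witten's "bubble of nothing" [W].

Write the round metric as $g_1=g_++\sin^2s\,d\theta^2$, where $g_+=ds^2+\cos^2s\,g_{S^{n-2}}$ and $0\le s\le\pi/2$.

**The neck.** Let $\zeta$ vanish for $t\le0$ and satisfy $\zeta''=e^{-1/t}(1-t)^{-2}$ on $(0,1)$. Then $\zeta'\ge0$, $\zeta'+\zeta'^2\le2\zeta''$, and $\zeta\to\infty$ as $t\to1$. Put $\psi(s)=\epsilon\,\zeta((s-\pi/4)/\epsilon)$ and
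$$g'=e^{-2\psi}g_++\beta^2e^{(2n-5)\psi}\sin^2s\,d\theta^2.$$
Near $s=0$ this is the metric of $S^n_\beta$. The conformal change and warped product formulas give
$$dv_{g'}=\beta e^{-3\psi/2}dv_{g_1},\qquad R_{g'}=e^{2\psi}\big(n(n-1)+\psi''+O(\psi'+\psi'^2)\big).$$
The scalar curvature does not depend on $\beta$. Fix $\epsilon$ so small that $R_{g'}\ge n(n-1)e^{2\psi}$.

Choose $s_0$ such that $\Theta=e^{\psi(s_0)/2}$ is a large dimensional constant, to be specified below. For small $\beta$, we have $g'\le e^{-2\psi}g_1$ on a fixed neighbourhood of $\{s\le s_0\}$. On that neighbourhood,
$$(a|du|^2_{g'}+R_{g'}u^2)\,dv_{g'}\ge\beta e^{\psi/2}\big(a|du|_{g_1}^2+n(n-1)u^2\big)dv_{g_1},\qquad dv_{g'}\le\beta\,dv_{g_1}.\tag{17}$$

**The cap.** The circles at $s=s_0$ have length $2\pi\ell$, with $\ell$ proportional to $\beta$. Fix a rotationally symmetric disc $D$ of Gauss curvature $K_D\ge0$ with a flat collar $[0,2]\times S^1$. Attach $\mathcal D=D\times S^{n-2}$ along $s=s_0$.

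On the first half of the collar, use the continuation of $g'$. On the second half, interpolate to the product of $\ell^2g_D$ with the round $S^{n-2}$ at $s=s_0$. This defines an edge-cone metric $g$ on $M=S^2\times S^{n-2}$.

As $\beta\to0$, the metric $\ell^{-2}g$ on $\mathcal D$ becomes $C^2$-close to the product of $D$ with a large sphere. The form $\int_D(a|du|^2+2K_Du^2)$ is coercive on $H^1(D)$. Hence, for small $\beta$, the energy on the cap satisfies
$$E_{\mathcal D}(u)\ge c\int_{\mathcal D}(|du|^2+\ell^{-2}u^2)\ge c'\|u\|_{L^{2^*}(\mathcal D)}^2,\tag{18}$$
where $c,c'$ depend only on $n$.

**The inequality.** Given $u\in H^1(M)$, cut it off within the first half of the collar. Regard the result as a function $\tilde u$ on the round sphere. By (17), (18) and the sharp Sobolev inequality on $S^n$,
$$Y_\beta\|u\|^2_{L^{2^*}(M\setminus\mathcal D)}\le\beta Y_n\|\tilde u\|_{2^*}^2\le\beta E_{g_1}(\tilde u)\le E_{M\setminus\mathcal D}(u)+C_n\Theta^{-1}E_{\mathcal D}(u).$$
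Take $\Theta\ge3C_n$, and then $\beta$ so small that $Y_\beta\le c'/3$. Using (18) once more, we obtain
$$E_g(u)\ge Y_\beta\|u\|_{2^*}^2+\tfrac13E_{\mathcal D}(u).$$

With (1), this gives $Y(M,g)=Y_\beta$. A minimizer would have $E_{\mathcal D}(u)=0$, so it would vanish on $\mathcal D$. This contradicts the strong maximum principle. ∎

## 8. Proof of Theorem C

Let $\beta>1$. We first show that a bounded smooth domain in $C_\beta$ containing the vertex in its interior satisfies
$$(\text{perimeter})^2>4\pi\,(\text{area}).\tag{19}$$

The metric is $e^{2\phi}|d\zeta|^2$, where $\phi=\log(\beta|\zeta|^{\beta-1})$ is subharmonic. On a Jordan domain $D$ with $0\notin\partial D$, let $H\ge\phi$ be the harmonic extension of $\phi|_{\partial D}$. As in the classical argument of Weil and Beckenbach–Radó, Carleman's inequality [C] gives
$$4\pi\int_De^{2\phi}\le4\pi\int_De^{2H}\le\Big(\int_{\partial D}e^\phi\Big)^2.$$
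The first inequality is strict if $0\in D$. Filling holes and summing over components proves (19).

Suppose $S^n_\beta$ has a minimizer. It is positive and continuous, and smooth off the edge [ACM1]. Concentration at a regular point gives $Y(S^n_\beta)\le Y_n$. By stereographic projection we obtain a positive continuous function $u$ on $\mathbb R^{n-2}\times C_\beta$, vanishing at infinity, with
$$a\int|du|^2\le Y_n\|u\|_{2^*}^2.$$

For each $y$, let $u^*(y,\cdot)$ be the radially decreasing function on $\mathbb R^2$ equimeasurable with $u(y,\cdot)$. Then $\|u^*\|_{2^*}=\|u\|_{2^*}$. Rearrangement does not increase $L^2$ distances. Applying this to difference quotients gives $\int|d_yu^*|^2\le\int|d_yu|^2$.

Fix $y$ for which $u(y,\cdot)$ has finite energy. Let $A(t)$ and $\mathsf P(t)$ be the area and perimeter of $\{u(y,\cdot)>t\}$. For almost every $t$ we have $\mathsf P^2\ge4\pi A$. By (19), the inequality is strict for almost every $t\in(0,u(y,0))$. The coarea proof of the Pólya–Szegő inequality therefore gives
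$$\int_{C_\beta}|du(y,\cdot)|^2\ge\int\frac{\mathsf P^2}{-A'}\,dt>\int\frac{4\pi A}{-A'}\,dt=\int_{\mathbb R^2}|du^*(y,\cdot)|^2.$$

Integrating in $y$ yields $a\int_{\mathbb R^n}|du^*|^2<Y_n\|u^*\|_{2^*}^2$. This contradicts the sharp Sobolev inequality on $\mathbb R^n$. ∎
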